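\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\hf}{\tfrac12}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GR}{\Gamma_{\mathbb R}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Subconvexity for Dedekind zeta functions of cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F66, 11R42; Secondary 11F72, 11M41.}
\keywords{Subconvexity, cubic fields, class group $L$-functions, spectral reciprocity.}

\begin{abstract}
For a cubic field $K$ of discriminant $d_K$ and fixed real $t$, we prove
\[\zeta_K(1/2+it)\ll_{t,\epsilon}|d_K|^{13/64+\epsilon}.\]
The same exponent holds for the $L$-functions of ring class characters of any
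fixed odd order. The proof exploits the sign of the dual moment in a spectral
reciprocity formula.
\end{abstract}
\maketitle

\section{Introduction}
The subconvexity problem for a family of $L$-functions of conductor $q$ asks
for a bound
\[L(1/2+it)\ll_{t,\epsilon} q^{1/4-\delta+\epsilon}\]
with $\delta>0$ as large as possible. For Dirichlet $L$-functions, Burgess
\cite{Bu} obtained $\delta=1/16$. In degree two, the known savings are much
smaller when the nebentypus has large conductor. This case contains the class
group $L$-functions of quadratic fields and the quotients $\zeta_K/\zeta$ for
non-Galois cubic fields $K$. The latter enter the cubic analogue of Duke's
theorem \cite{ELMV}.

For primitive nebentypus, Duke, Friedlander and Iwaniec \cite{DFI2} obtained
$\delta=1/23041$. Blomer, Harcos and Michel \cite{BHM} obtained $\delta=1/1889$
for every non-trivial nebentypus, and so for every cubic field. Michel and
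Venkatesh \cite{MV} proved subconvexity over number fields with an unspecified
exponent. For prime level $q$ and primitive nebentypus $\chi$, Blomer and Khan
\cite{BK2} reached $\delta=1/128$ through a reciprocity formula of the shape
\begin{equation}\label{shape}
\sum_{f\text{ of level }q}|L(1/2,f)|^4\lambda_f(\ell)\ \rightsquigarrow\
\Big(\frac q\ell\Big)^{1/2}\sum_{g\text{ of level }\ell}
L(1/2,g)^3L(1/2,g\otimes\bar\chi).
\end{equation}
Recently Yang \cite{Ya} gave explicit exponents for arbitrary central characters
over number fields, with applications to ring class $L$-functions; see also
Humphries and Yang \cite{HY}. The amplifier in \cite{BK2,Ya} is supported on
primes and their squares. If it has length $X$, then even the Lindel\"of
hypothesis, applied on the right of \eqref{shape}, gives only
$|L(1/2,f)|^4\ll q^\epsilon(qX^{-1/2}+q^{1/2}X)$, that is, $\delta=1/24$.
For cubic fields we obtain $\delta=3/64$.

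Throughout, $T\ge1$ is fixed and $t\in[-T,T]$. Implied constants may depend on
$T$ and $\epsilon$.

\begin{theorem}\label{cubic}
For every cubic field $K$ we have $\zeta_K(1/2+it)\ll|d_K|^{13/64+\epsilon}$.
\end{theorem}

This follows from a bound for automorphic forms. Let $\chi$ be a primitive
quadratic character of conductor $D>1$, and let $D\mid q$. Let $f_0$ be a
cuspidal newform of level $q$ and nebentypus $\chi$. We assume that $f_0$ is
either holomorphic of weight one, or an even Maass form of eigenvalue $1/4$ with
$|\lambda_{f_0}(p)|\le2$ for all primes $p$.

\begin{theorem}\label{main}
Put $X=D^{1/8}q^{3/16}$, and let $H\ge1$ be such that
\[\sum_{n\le X,\ (1*\chi)(n)\ne0}|\lambda_{f_0}(n)|\ge X/H.\]
Then $L(1/2+it,f_0)L(1/2-it,f_0)\ll H^{144}q^{13/32+\epsilon}$.
\end{theorem}

\begin{corollary}\label{ring}
Let $\psi$ be a ring class character of a quadratic field, trivial at the
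infinite places, and let $q$ be the conductor of $L(s,\psi)$ over $\mathbb Q$.
\begin{enumerate}
\item[(i)] If $\psi$ has odd order $k$, then
$L(1/2+it,\psi)\ll_kq^{13/64+\epsilon}$.
\item[(ii)] Assume that there is $\sigma_0<1$ such that no finite order Hecke
$L$-function of any number field vanishes in $\Re s>\sigma_0$. Then the bound in
{\rm(i)} holds uniformly for all $\psi$. Moreover
$L(1/2,f_0)\ll q^{13/64+\epsilon}$ for every weight one newform $f_0$ of level
$q$ with quadratic nebentypus.
\end{enumerate}
\end{corollary}

The assumption in (ii) is the main result of the preprint \cite{Liu}, which
builds on \cite{OA}. We use it nowhere else. Our exponent falls short of the
Burgess exponent $12/64$, and we do not track the dependence on $T$, which is
polynomial in \cite{BHM}.

The main point of the proof is that for quadratic $\chi$ the right side of
\eqref{shape} is non-negative at every level $\ell$, oldforms included
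(Lemma \ref{local}). We may therefore replace the amplifier coefficients by a
smooth weight on $\ell$ and apply \eqref{shape} backwards. The sum over $\ell$ is
then shortened by the functional equation of $L(s,f)$. No subconvex bound for
twists of cusp forms is needed. The argument also gives the following estimate,
which is Lindel\"of-consistent for $M\ge D^{5/8}$.

\begin{theorem}\label{mixed}
Let $g$ run over the even cuspidal Maass newforms with trivial nebentypus,
spectral parameter $|t_g|\le T$, and level at most $M$ and prime to $D$. Then
\[\sum_gL(1/2,g)^3L(1/2,g\otimes\chi)\ll(DM)^\epsilon(M^2+D^{5/4}).\]
\end{theorem}

To keep control of signs, we derive \eqref{shape} by expanding a product of four
Eisenstein series in two ways. This method is due to Michel and Venkatesh
\cite{MV}, and was developed by Zacharias \cite{Zac}. The use of non-negative
central values in subconvexity goes back to Conrey and Iwaniec \cite{CI}, and
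that of oldforms at auxiliary levels to Iwaniec \cite{Iw}. Blomer and Khan
\cite{BK1} summed a reciprocity formula over the twist to bound a fifth moment.
Amplifiers built from split primes appear in \cite{DFI1}.

\section{Preliminaries}
We write $q=Dr$ and $\iota(N)=[\mathrm{SL}_2(\mathbb Z):\Gamma_0(N)]$. We let
$\theta=7/64$ be the exponent of Kim and Sarnak \cite{Kim}. The mean of $F$ over
$\Gamma_0(N)\backslash\mathbb H$ for the invariant probability measure is denoted
by $\av F$. It does not depend on $N$.

\subsection{Newforms}
Let $\omega$ be $\chi$ or the trivial character. Let $D_\omega$ be its conductor,
and write $\omega(-1)=(-1)^\kappa$ with $\kappa\in\{0,1\}$. We work with
unitarily normalized forms of weight $\kappa$ and nebentypus $\omega$. The word
\emph{newform} includes the unitary Eisenstein newforms (see \cite{Yo}). Odd
forms of weight zero never contribute below, and we discard them.

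The non-constant Fourier terms of a newform $f$ are
$\lambda_f(|n|)|n|^{-1/2}W_f(ny)e(nx)$, where we normalize the even part of $W_f$
to be $|y|^{(1+\kappa)/2}K_{it_f+\kappa/2}(2\pi|y|)$. The gamma factor of $f$ is
$\GR(s+\kappa+it_f)\GR(s-it_f)$. We write $\Lambda$ for an $L$-function
multiplied by its gamma factor, with no power of the conductor. For $f$ of level
$N$ we have
\begin{equation}\label{rs}
\sum_{n\le x}|\lambda_f(n)|^2\ll x\big(xN(1+|t_f|)\big)^\epsilon .
\end{equation}
If $f$ is cuspidal, then
$\av{|f|^2}=N^{o(1)}(2+|t_f|)^{O(1)}e^{-\pi|t_f|}$. See \cite[\S19]{DFI2} and
\cite{HL} for these facts. We write $\mathrm df$ for the spectral measure on
newforms. It gives a cusp form the mass $1/\av{|f|^2}$.

\begin{lemma}\label{guo}
Let $g$ be a newform with trivial nebentypus, and put
$L(s,g,\omega)=\sum_n\lambda_g(n)\omega(n)n^{-s}$. Then
$\Lambda(\hf,g,\omega)\ge0$.
\end{lemma}
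\begin{proof}
Central values of cuspidal representations of $\mathrm{PGL}(2)$ are non-negative
\cite{Guo}. For Eisenstein series they are absolute squares. The omitted Euler
factors at $p\mid D_\omega$ are positive at $s=1/2$.
\end{proof}

\subsection{Oldforms}\label{old}
Let $g$ be a newform of level $\ell_0\mid\ell$ with trivial nebentypus. For a
prime $p\mid\ell$, let $p^n\,\|\,\ell/\ell_0$ and $\nu=\lambda_g(p)p^{-1/2}$. Let
$\eta=1/p$ if $p\nmid\ell_0$, and $\eta=0$ otherwise. Put
\[h(Y)=1-\nu Y+\eta Y^2,\qquad u=\frac{\nu}{1+\eta},\qquad
N_0=(1-u^2)(1-\eta^2).\]
Then $u$ is real, and $1-|u|\gg1$ because $\theta<1/2$.

We identify the dilation $z\mapsto p^jz$ with $Y^j$. The span of the $g(dz)$,
$d\mid\ell/\ell_0$, becomes the tensor product over $p\mid\ell$ of the spaces of
polynomials of degree at most $n$. By \cite[Lemma 2]{BM}, and \cite[\S8]{Yo} for
Eisenstein series, an orthogonal basis of the local factor is given by
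\[\phi_0=1,\qquad\phi_1=Y-u,\qquad\phi_i=Y^ih(1/Y)\quad(i\ge2),\]
with squared norms $1$, $1-u^2$ and $N_0$ respectively. The trace of $\phi_i$ to
a level not divisible by $p^{i+v_p(\ell_0)}$ is zero. For $n\ge1$, induction
gives the Christoffel--Darboux formula
\begin{equation}\label{cd}
\mathcal K_n(Y,Y'):=N_0\sum_{i\le n}\frac{\phi_i(Y)\phi_i(Y')}{\|\phi_i\|^2}
=\frac{h(Y)h(Y')-(YY')^{n+1}h(1/Y)h(1/Y')}{1-YY'}.
\end{equation}

\subsection{Eisenstein series}
For $s=1/2+\alpha$ we define, by meromorphic continuation,
\[E_\omega(z,\alpha)=\frac{D_\omega^s\,\GR(2s+\kappa)}2\sum_{(c,d)\ne(0,0)}
\omega(d)\Big(\frac{|D_\omega cz+d|}{D_\omega cz+d}\Big)^{\kappa}
\frac{y^s}{|D_\omega cz+d|^{2s}}.\]
We put $\widetilde E_\omega(z,\alpha)=\overline{E_\omega(z,\bar\alpha)}$ and
$E=E_1=\widetilde E_1$. Up to a positive constant, the non-constant terms of
$E_\omega$ are $D_\omega^{-\alpha}$ times those of the newform whose $L$-function
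is $L(\,\cdot-\alpha,\omega)\zeta(\,\cdot+\alpha)$. After translation by
$\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in
\mathrm{SL}_2(\mathbb Z)$, the constant term of $E_\omega$ is
\begin{equation}\label{const}
\mathbf 1_{D_\omega\mid c}\,\omega(a)D_\omega^{1/2+\alpha}
\Lambda(1+2\alpha,\omega)y^{1/2+\alpha}
+e_\omega\,\omega(c)D_\omega^{-\alpha}\Lambda(1-2\alpha,\omega)y^{1/2-\alpha},
\end{equation}
where $|e_\omega|=1$. For $E_\omega(Nz,\alpha)$ one replaces $(a,c,y)$ by
$(Na/e,\,c/e,\,e^2y/N)$, with $e=(N,c)$. Sorting the defining sum by $(d,N)$, we
also get
\begin{equation}\label{decomp}
E_\omega(Nz,\alpha)=(D_\omega N)^s\,\GR(2s+\kappa)\sum_{eN'=N}
\frac{\omega(e)}{e^{2s}}L^{(N')}(2s,\omega)\,\mathbf E_{D_\omega N'}(z,s).
\end{equation}
Here $\mathbf E_M$ is the Eisenstein series at $\infty$ for $\Gamma_0(M)$, and
the superscript removes the Euler factors at $p\mid N'$.

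\subsection{Regularized Parseval formula}
We follow Zagier \cite{Za} and \cite[\S4.3]{MV}. Suppose that in each cusp $F$ is
a finite linear combination of powers $y^w$ with $w\ne1$, plus a rapidly decaying
function. Then $\av F$ denotes the constant term in the expansion of the
truncated integral in powers of the truncation height. It is invariant under
translation by $\mathrm{GL}_2^+(\mathbb Q)$. For generic parameters, it vanishes
on an Eisenstein series and on a product of two Eisenstein series.
Rankin--Selberg unfolding remains valid, with the powers $y^w$ omitted.

Let $\Phi$ and $\overline\Psi$ be smooth automorphic functions of this kind, of
the same weight and nebentypus, all of whose exponents have $\Re w$ close to $1$.
If the nebentypus is trivial, assume that $\av\Phi=0$. Let $\mathcal E_\Phi$ be
the combination of Eisenstein series $E_{\mathfrak a}(z,w)$ with the same terms
$y^w$ as $\Phi$. Let $\Spec(\Phi,\Psi)$ be the integral of
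$\av{\Phi\bar\varphi}\av{\varphi\Psi}$ over an orthonormal basis $\varphi$ of the
cuspidal and continuous spectrum.

\begin{lemma}\label{parseval}
For generic exponents,
\[\av{\Phi\Psi}=\Spec(\Phi,\Psi)+\av{\mathcal E_\Phi\Psi}
+\av{\Phi\,\mathcal E_\Psi}.\]
In holomorphic families, $\Spec(\Phi,\Psi)$ is holomorphic also at non-generic
exponents.
\end{lemma}
\begin{proof}
The identity is Parseval's formula for the square-integrable functions
$\Phi-\mathcal E_\Phi$ and $\Psi-\mathcal E_\Psi$. For the second claim, apply
$\prod_w(\Delta-w(1-w))$ to $\Phi$, and likewise to $\Psi$. The resulting
functions decay rapidly. Their spectral coefficients at the eigenvalue
$\lambda\ge3/16$ are the original ones multiplied by $\prod_w(\lambda-w(1-w))$,
which is bounded away from zero.
\end{proof}

\section{Unfolding}
Below, $c_\kappa$ denotes a positive constant depending only on $\kappa$, not
always the same one. The archimedean integral in both lemmas is
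\[\int_0^\infty K_{it_1+\kappa/2}(2\pi y)K_{it_2}(2\pi y)y^{s+\kappa/2}
\frac{\mathrm dy}y=\frac{c_\kappa}{\GR(2s+\kappa)}
\prod_\pm\GR(s+\kappa+it_1\pm it_2)\GR(s-it_1\pm it_2).\]

\begin{lemma}\label{fside}
For a newform $f$ of level $q$ and nebentypus $\chi$,
\[\av{\bar f(z)E(z,\alpha)E_\chi(rz,\beta)}=c_\kappa
\frac{q^{1/2+\beta}}{\iota(q)}\prod_\pm\Lambda(\hf+\beta\pm\alpha,\bar f).\]
\end{lemma}
\begin{proof}
Insert \eqref{decomp}. The terms with $e>1$ vanish since $f$ is new. Unfolding
the term $e=1$ gives the formula.
\end{proof}

Now let $g$ and $p\mid\ell$ be as in \S\ref{old}. Given $\omega,\alpha,\beta$,
put
\[A=p^\alpha,\quad A'=\omega(p)p^{-\alpha},\quad B=p^{-\beta},\quad
B'=\omega(p)p^\beta .\]
We define a functional $J=J^\omega_{\alpha,\beta}$ on polynomials $F$. If
$\omega(p)=0$, we set $J(F)=A^nF(B/A)$. Otherwise we set
\begin{equation}\label{J}
J(F)=\sum_A\sum_B\frac{AB\,h(A'/B)}{(A-A')(B-B')}A^nF(B/A),
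\end{equation}
where $\sum_A$ runs over the two orderings of $(A,A')$, and $\sum_B$ over those
of $(B,B')$. In this case put $\sigma_m=\sum_AA^{m+1}/(A-A')$ and
$\tau_m=\sum_BB^{m+1}/(B-B')$ for $m\in\mathbb Z$. Then
\[J(Y^j)=\sigma_{n-j}\tau_j-\omega(p)\nu\sigma_{n-j-1}\tau_{j-1}
+\eta\sigma_{n-j-2}\tau_{j-2},\]
so $J$ is entire in $\alpha$ and $\beta$. On the orthogonal basis,
\begin{equation}\label{Jphi}
\begin{gathered}
J(\phi_0)=\sigma_n-\omega(p)\eta\sigma_{n-2},\qquad
J(\phi_1)=\sigma_{n-1}(\tau_1-u\sigma_1),\\
J(\phi_i)=\sigma_{n-i}\sum_B\frac{B^{i+1}h(A/B)h(A'/B)}{B-B'}\qquad(i\ge2).
\end{gathered}
\end{equation}

\begin{lemma}\label{gside}
Let $\varphi=\bigotimes_{p\mid\ell}F_p$ lie in the oldclass of $g$ at level
$\ell$. Then $\av{\varphi(z)E_\omega(\ell z,\alpha)\widetilde E_\omega(z,\beta)}$
equals
\[c_\kappa\frac{(D_\omega\ell)^{1/2}}{\iota(D_\omega\ell)}
D_\omega^{\alpha-\beta}\ell_0^\alpha\,\Lambda(\hf+\alpha+\beta,g)
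\Lambda(\hf+\alpha-\beta,g,\omega)\prod_{p\mid\ell}J^\omega_{\alpha,\beta}(F_p).\]
If $\omega=\chi$ and $(\ell,q)=1$, replacing $z$ by $rz$ in both Eisenstein
series multiplies this by a factor $\Upsilon_g(r)$ independent of $\ell$ and
$\varphi$. For $\Re(\alpha+\beta)\ge-1/2$ we have
$\Upsilon_g(r)\ll r^{-1/2+\epsilon}\max_{d\mid r}|\lambda_g(d)|$.
\end{lemma}
\begin{proof}
We may assume that each $F_p$ is some $\phi_i$. Insert \eqref{decomp} with
$N=\ell$. A term vanishes unless $v_p(e)\le n-i$ for every $p$, and we unfold the
others. The resulting Dirichlet series is an Euler product. Its factor at
$p\mid\ell$, divided by the local factors of the two $L$-functions in the
statement, is
\[Z(F_p)=\sum_B\frac{B\,F_p(B/A)h(B'/A)}{B-B'}.\]
Let $p^k\,\|\,\ell$. Relative to $p^{k/2}/\iota(p^k)$, the term with $v_p(e)=j<k$
has weight $A^k(A'/A)^j$ when $\omega(p)\ne0$. When $\omega(p)=0$ only $j=0$
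occurs, and the claim follows at once.

Let $\omega(p)\ne0$. If $i+v_p(\ell_0)\ge1$, the sum over $j\le n-i$ gives
$A^{k-n}\sigma_{n-i}A^iZ(\phi_i)$. This agrees with \eqref{Jphi}, because
\[Z(\phi_0)=1-\eta A'/A,\qquad AZ(\phi_1)=\tau_1-u\sigma_1,\qquad B'/A=A'/B.\]
If $i=v_p(\ell_0)=0$, the term $j=k$ has the extra factor
$(1+\eta)L_p(2s,\omega)=(1+\eta)/Z(\phi_0)$. The total is then
\[(1-\eta A'/A)\sum_{j<k}A^{k-j}A'^{\,j}+(1+\eta)A'^{\,k}
=\sigma_k-\omega(p)\eta\sigma_{k-2},\]
as required.

For the last claim, write $r=r_1r_2$ with $r_1\mid D^\infty$ and $(r_2,D)=1$.
The dilation by $r_2$ acts on $g$ as a Hecke operator, with eigenvalue
\[r_2^{1/2}\iota(r_2)^{-1}\sum_{e^2\mid r_2}\mu(e)e^{-1}\lambda_g(r_2/e^2).\]
At $p^a\,\|\,r_1$, unfolding replaces $\lambda_g(p^j)$ by
$p^{-a/2}\lambda_g(p^{a+j})$ in the series $\sum_j\lambda_g(p^j)p^{-j(s+\beta)}$.
This multiplies the series by
$p^{-a/2}(\lambda_g(p^a)-\lambda_g(p^{a-1})p^{-s-\beta})$.
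\end{proof}

By analytic continuation, both lemmas also hold for non-unitary Eisenstein
series $f$ and $g$.

\section{Spectral reciprocity}
In this section we assume that
\begin{equation}\label{hyp}
\text{either }(\ell,q)=1,\qquad\text{or }r=1\text{ and }D\nmid\ell .
\end{equation}
For $\mathbf a=(\alpha_1,\alpha_2,\beta_1,\beta_2)$ with small real parts, put
\[\Phi(z)=E(z,\alpha_1)E_\chi(rz,\beta_1),\qquad
\Psi(z)=E(z,\alpha_2)\widetilde E_\chi(rz,\beta_2).\]
Let $T_\ell^*$ be the adjoint of the $\ell$-th Hecke operator at level $q$, and
define $R(\ell)=\Spec(T_\ell^*\Phi,\Psi)$. When $\alpha_1,\alpha_2$ are imaginary
and $\beta_1=\beta_2=0$, we write this as
\[R(\ell)=\int\overline{\lambda_f(\ell)}\dd\mu_{\alpha_1,\alpha_2}(f).\]
If $\alpha_1=\alpha_2$, then $\Psi=\bar\Phi$, so $\mu_{\alpha,\alpha}$ is a
positive measure.

We now describe the dual side at the same parameters. For $n\ge1$ put
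\begin{equation}\label{Sn}
S_n=\sum_{i\le n}\frac{J^1_{\alpha_1,\alpha_2}(\phi_i)J^\chi_{0,0}(\phi_i)}
{\|\phi_i\|^2},\qquad s_n=\frac{S_n}{1+\eta},
\end{equation}
and put $s_0=1$. Define
\[C_g(\ell)=\prod_{p^n\|\ell/\ell_0}\ \sum_{0\le j\le n/2}\chi(p)^js_{n-2j},
\qquad
\mathrm dm(g)=c_\kappa\frac{D^{1/2}\ell_0}{\iota(D)\iota(\ell_0)}
\Lambda(\hf,g)\Lambda(\hf,g,\chi)\dd g .\]
The measure $m$ is positive by Lemma \ref{guo}. With $g$ running over the
newforms of level $\ell_0$, put
\begin{equation}\label{P}
P(\ell)=\sum_{\ell_0\mid\ell}\ell_0^{\alpha_1}\int
\Lambda(\hf+\alpha_1+\alpha_2,g)\Lambda(\hf+\alpha_1-\alpha_2,g)
\Upsilon_g(r)C_g(\ell)\dd m(g).
\end{equation}

Finally, let $\xi_\gamma(\ell)=\sum_{ab=\ell}\chi(a)(b/a)^\gamma$ be the
eigenvalue of $T_\ell^*$ on $E_\chi(\cdot,\gamma)$. For a prime $p_0\nmid q$ put
\[\mathcal T(x)=\prod_{\gamma=\pm1/2\pm it}(x-\xi_\gamma(p_0)),\qquad
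\mathcal T(T^*_{p_0})^2=\sum_{j\le8}b_jT^*_{p_0^j}.\]

\begin{lemma}\label{recip}
Let $\alpha_1,\alpha_2\in[-2iT,2iT]$ and $\beta_1=\beta_2=0$.
\begin{enumerate}
\item[(a)] If $r=1$ and $D\nmid\ell$, then
\[R(\ell)=\ell^{-1/2}P(\ell)+O\big((D\ell)^\epsilon
(\ell^{-1/2}+\ell^{1/2}D^{-1/2})\big).\]
\item[(b)] If $\alpha_1=\alpha_2=it$ and $(\ell,qp_0)=1$, then
\[\sum_{j\le8}b_j\big(R(\ell p_0^j)-(\ell p_0^j)^{-1/2}P(\ell p_0^j)\big)
\ll p_0^{O(1)}(q\ell)^\epsilon\ell^{-1/2}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathbf a_0$ be the given point. The degenerate terms below are singular
only on hyperplanes $\mathbf n\cdot\mathbf a=0$ with
$\mathbf 0\ne\mathbf n\in\{0,\pm1,\pm2\}^4$. We choose a circle
$\mathbf a=\mathbf a_0+\zeta(1,10,100,1000)$, of radius $|\zeta|\asymp\epsilon$,
that stays at distance $\gg\epsilon$ from these hyperplanes. We first work on
this circle, and omit factors $(q\ell)^{O(\epsilon)}$ from all bounds.

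Put $\Phi_m=E(mz,\alpha_1)E(z,\alpha_2)$. Let $\Psi_m$ be the average of
$E_\chi(rmz,\beta_1)\widetilde E_\chi(rz,\beta_2)$ over
$\Gamma_0(qm)\backslash\Gamma_0(m)$. Regrouping the four Eisenstein series gives
$\av{\Phi(mz)\Psi(z)}=\av{\Phi_m\Psi_m}$. Splitting $T_\ell^*$ into double
cosets, we obtain
\begin{equation}\label{regroup}
\av{(T_\ell^*\Phi)\Psi}=\ell^{-1/2}\sum_{e^2m=\ell}\chi(e)
\frac{\iota(qm)}{\iota(q)}\av{\Phi_m\Psi_m}.
\end{equation}
We apply Lemma \ref{parseval} to both sides.

\emph{The right side.} By \eqref{hyp} we have
$\iota(qm)/\iota(q)=\iota(Dm)/\iota(D)$. So Lemma \ref{gside} shows that the
spectral terms sum to a holomorphic function whose value at $\mathbf a_0$ is
$\ell^{-1/2}P(\ell)$.

To bound the degenerate terms, consider a cusp $a/c$ and put $v=(c,m)$. By
\eqref{const}, the coefficient of each power $y^w$ in $\Phi_m$ depends only on
$v$ and is $\ll vm^{-1/2}$. We claim that the same holds for $\Psi_m$. In
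$E_\chi(rmz,\beta_1)\widetilde E_\chi(rz,\beta_2)$, a product of two different
terms of \eqref{const} can be non-zero only if $D\mid m$, which is excluded. The
other products depend only on $(c,qm)$, since $\chi$ is quadratic. They are
$\ll vm^{-1/2}(c/v,q)$. For $d\mid q$, the proportion of cosets in the average
with $vd\mid c$ is at most $1/d$. This proves the claim.

The growing term of $E(dz,w-\hf)$ at this cusp is $\Lambda(2w)((d,v)^2y/d)^w$.
The matrix $\big((d,v)^{2w}(dv)^{-w}\big)_{d,v\mid m}$ is a tensor product of
matrices $(p^{-w|i-j|})_{i,j}$. Their inverses are tridiagonal with bounded
entries. Hence $\mathcal E_{\Phi_m}$ and $\mathcal E_{\Psi_m}$ are combinations
of series $E(dz,w-\hf)$, $d\mid m$, with coefficients $\ll m^{-1/2}$. Now apply
Lemma \ref{gside} with $g=E(\cdot,w-\hf)$. Here $\Upsilon_g(r)\ll1$. The twisted
$L$-value is a product of two values of $\Lambda(\cdot,\chi)$ with real parts
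near $0$ and $1$, so it is $\ll D^{1/2}$. Thus each of these series has mean
$\ll m^{-1/2}$ against $\Phi_m$ or $\Psi_m$. The degenerate terms therefore
contribute $O(\ell^{-1/2})$ to \eqref{regroup}.

\emph{The left side.} The spectral term is $R(\ell)$. Each of the four growing
terms of $\Phi$ is a product of sections of two principal series. It is therefore
a section, unramified outside $q$, of the principal series that induces
$E_\chi(\cdot,\gamma)$, for some $\gamma=\beta_1\pm\hf\pm\alpha_1$. The same
argument applies to $\Psi$. So the degenerate terms have the form
\begin{equation}\label{deg}
\sum_{\gamma\in\mathcal G}c_\gamma\,\xi_\gamma(\ell),\qquad
\mathcal G=\{\beta_1\pm\hf\pm\alpha_1,\ -\beta_2\pm\hf\pm\alpha_2\},
\end{equation}
with $c_\gamma$ independent of $\ell$.

Suppose that $r=1$. Comparing constant terms in \eqref{const}, we see that
$\mathcal E_\Phi$ is a combination of four series $E_\chi(\cdot,\gamma)$ with
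coefficients $\ll D^{-1/2}$. By Lemma \ref{fside},
\[\av{E_\chi(\cdot,\gamma)\Psi}\ll D^{-1/2-\Re\gamma}
\prod_\pm|\Lambda(\hf+\beta_2\pm\alpha_2-\gamma,\chi)|\ll1\]
for $\Re\gamma$ near either $1/2$ or $-1/2$. We treat $\mathcal E_\Psi$ in the
same way. Hence \eqref{deg} is $\ll\ell^{1/2}D^{-1/2}$. The difference of the two
spectral sides is holomorphic in $\zeta$, so the maximum principle gives (a).

For (b), define $b_j(\mathbf a)$ by
$\prod_{\gamma\in\mathcal G}(T^*_{p_0}-\xi_\gamma(p_0))
=\sum_jb_j(\mathbf a)T^*_{p_0^j}$. These coefficients are holomorphic, and
$b_j(\mathbf a_0)=b_j$. For $\gamma\in\mathcal G$ we have
$\sum_jb_j(\mathbf a)\xi_\gamma(\ell p_0^j)=0$. So \eqref{deg} drops out of this
combination, and the maximum principle gives (b).
\end{proof}

\section{Analysis of $C_g(\ell)$}
We call an integer \emph{admissible} if its valuation is even at every prime $p$
with $\chi(p)=-1$. We put $G(\ell)=\prod_{p\mid\ell}|\cos(t\log p)|$.

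\begin{lemma}\label{local}
For imaginary $\alpha_1,\alpha_2$ we have $C_g(\ell)\ll\ell^\epsilon$, and
$C_g(\ell)=0$ unless $\ell/\ell_0$ is admissible. For
$(\alpha_1,\alpha_2)=(0,2it)$ we have $C_g(\ell)\ge0$. If in addition
$(\ell,D)=1$ and $\ell/\ell_0$ is admissible, then
$C_g(\ell)\gg\ell^{-\epsilon}G(\ell)^2$.
\end{lemma}

By \eqref{Jphi} we have $S_n\ll(n+1)^5$, which gives the upper bound. We prove
the other claims one prime at a time, and may assume that $n\ge1$. We write
$a=p^{2it}$. Formulas with vanishing denominators are understood by continuity.

\subsection{$\chi(p)=1$}
We first allow general $\beta_1,\beta_2$ in the second functional in \eqref{Sn}.
Then $N_0S_n$ is obtained by applying \eqref{J} in each variable of
\[\mathcal K_n(Y,Y')=\frac{h(Y)h(Y')}{1-YY'}
+(YY')^n\frac{h(1/Y)h(1/Y')}{1-1/(YY')}.\]
Let $A,B$ and $A_*,B_*$ be the summation variables of the two functionals. In the
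first term, the product of the four values of $h$ does not depend on the choice
of $B$ and $B_*$. The sum over these is evaluated by
\[\sum_B\sum_{B_*}\frac1{(1-B^{-2})(1-B_*^{-2})(1-xBB_*)}
=\frac{1-x^2}{\prod_{B,B_*}(1-xBB_*)},\qquad x=\frac1{AA_*}.\]
The second term gives the same expression with $(A,A_*)$ and $(B,B_*)$
interchanged.

Put
$(v_1,\dots,v_4)=(\alpha_1+\alpha_2,\alpha_1-\alpha_2,\beta_1+\beta_2,
\beta_1-\beta_2)$. Let $\mathbf e$ run over the eight vectors in $\{\pm1\}^4$
with $e_1e_2e_3e_4=1$. The numbers $\rho_{\mathbf e}=p^{\sum_ie_iv_i/2}$ are the
four values of $AA_*$ and the four values of $BB_*$. We obtain
\[N_0S_n=\sum_{\mathbf e}\rho_{\mathbf e}^{\,n}\,
\frac{(1-\rho_{\mathbf e}^{-2})^2}
{\prod_{\mathbf e'\ne\mathbf e}(1-\rho_{\mathbf e'}/\rho_{\mathbf e})}
\prod_{i=1}^4h(p^{-e_iv_i}).\]
This is symmetric in $v_1,\dots,v_4$. So we may replace $(2it,-2it,0,0)$ by
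$(2it,0,-2it,0)$. Since $J^1_{\alpha,\beta}$ is even in each parameter, we get
\[S_n=\sum_{i\le n}J^1_{it,it}(\phi_i)^2/\|\phi_i\|^2,\]
which is a sum of squares of real numbers. Here
$\sigma_1=\tau_1=2\cos(t\log p)$, and \eqref{Jphi} gives
\[J(\phi_0)=(1+\eta)\sigma_n-\eta\sigma_1\sigma_{n-1},\qquad
J(\phi_1)=(1-u)\sigma_1\sigma_{n-1}.\]
As $\sigma_n^2-\sigma_1\sigma_n\sigma_{n-1}+\sigma_{n-1}^2=1$, it follows that
$S_n\gg\sigma_n^2+\sigma_1^2\sigma_{n-1}^2\gg\sigma_1^2$. Hence
$\sum_js_{n-2j}\ge s_n\gg\cos^2(t\log p)$.

\subsection{$\chi(p)=-1$}
For $J^\chi_{0,0}$ we have $\sigma_m=\tau_m=\mathbf 1_{2\mid m}$. So this
functional vanishes for odd $n$, whatever $\alpha_1,\alpha_2$ are. Now let
$n=2m$. By \eqref{Jphi}, its value on $\phi_i$ is $1+\eta$ for $i=0$, zero for
odd $i$, and $h(1)h(-1)=(1+\eta)^2(1-u^2)$ for even $i\ge2$.

Put $Q_j=\Im(a^{j+1}h(\bar a))/\Im a$, so that $Q_0=1-\eta$. For $j\ge1$,
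\[J^1_{0,2it}(\phi_{2j})=(2m-2j+1)\frac{\Im(a^{2j+1}h(\bar a)^2)}{\Im a}
=(2m-2j+1)(Q_j^2-Q_{j-1}^2).\]
Let $F_m=1+(1-\eta)^{-1}\sum_{j=1}^mQ_j^2$. Partial summation gives
\[s_{2m}=2m+1-\eta(2m-1)+\frac1{1-\eta}\sum_{j=1}^m(2m-2j+1)(Q_j^2-Q_{j-1}^2)
=F_m+F_{m-1}.\]
Since $s_0=F_0$, we conclude that $\sum_j(-1)^js_{2m-2j}=F_m\ge1$.

\subsection{$\chi(p)=0$}
Here $J^\chi_{0,0}(F)=F(1)$, so
$N_0S_n=J^1_{\alpha_1,\alpha_2}(\mathcal K_n(1,\cdot))$. We insert \eqref{cd}
into \eqref{J} and use
\[\sum_B\frac B{(B-B')(A-B)}=\sum_A\frac A{(A-A')(A-B)}=\frac1{A+A'-B-B'}.\]
At $(\alpha_1,\alpha_2)=(0,2it)$ the result is
\[N_0S_n=h(1)\,\frac{\mathcal K_{n+1}(a,\bar a)
-a^{n+1}\mathcal K_{n+1}(\bar a,\bar a)}{2-a-\bar a}.\]
This is real, and $h(1)>0$. The sum in \eqref{cd} shows that
$|\mathcal K_{n+1}(\bar a,\bar a)|\le\mathcal K_{n+1}(a,\bar a)$. Hence
$S_n\ge0$. This completes the proof of Lemma \ref{local}.

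\section{Summation over the level}
In this section $r=1$. We write $R_t$ and $P_t$ for $R$ and $P$ at
$(\alpha_1,\alpha_2)=(0,2it)$. By \eqref{P} and Lemma \ref{local},
\begin{equation}\label{pos}
P_t(\ell)=\sum_{\ell_0\mid\ell}\int|\Lambda(\hf+2it,g)|^2C_g(\ell)\dd m(g)\ge0 .
\end{equation}

\begin{lemma}\label{key}
For $M\ge1$,
\[\sum_{\ell\le M,\ (\ell,D)=1}P_t(\ell)\ll(DM)^\epsilon
\big(D^{3/4}+M^2D^{-1/2}\big).\]
\end{lemma}

The proof occupies the rest of this section. We omit factors $(DM)^\epsilon$, and
it is enough to treat $M\le\ell\le2M$. We fix a smooth $V\ge0$ that is supported
in $[1/2,3]$ and equal to $1$ on $[1,2]$.

\subsection{The measures}
Every form of level $D$ and nebentypus $\chi$ is new. So Lemma \ref{fside} gives
\[\mathrm d\mu_{\alpha_1,\alpha_2}(f)=c_\kappa\frac D{\iota(D)^2}
\prod_\pm\Lambda(\hf\pm\alpha_1,\bar f)\Lambda(\hf\pm\alpha_2,f)\dd f .\]
Lemma \ref{recip}(a) with $\ell=1$, together with the convexity bound for
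$L(1/2,g,\chi)$, shows that $\mu_{\alpha,\alpha}$ has total mass $\ll1$. By the
Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
\int|F|\,|\mathrm d\mu_{0,2it}|\ll\Big(\int|F|^2\dd\mu_{0,0}\Big)^{1/2}
\end{equation}
for any function $F$. By Stirling's formula these measures decay exponentially in
$t_f$, so we may ignore the range $|t_f|>D^\epsilon$.

The function $L(s,f)$ has a pole only when $f$ is one of the series
$E_\chi(\cdot,iv)$. For these, \eqref{decomp} shows that
$\mathrm df\ll|\Lambda(1+2iv,\chi)|^{-2}\dd v$. By the bounds of Siegel and
Burgess, their total mass for $|\mu_{0,2it}|$ is
$\ll D^{-1}(D^{3/16})^4=D^{-1/4}$. Their poles therefore contribute
$O(MD^{-1/4})$ to each of the two smooth sums below.

\subsection{A first estimate}
We apply Mellin inversion to
$\sum_{(\ell,D)=1}\overline{\lambda_f(\ell)}V(\ell/M)$ and move the contour to
$\Re s=-\epsilon$. By the functional equation and \eqref{rs}, the sum is
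$\ll D^{1/2}$ apart from the polar term. We integrate this against $\mu_{0,2it}$
and use Lemma \ref{recip}(a). This gives
\begin{equation}\label{first}
\begin{aligned}
\sum_{(\ell,D)=1}\frac{P_t(\ell)}{\ell^{1/2}}V\Big(\frac\ell M\Big)
&\ll D^{1/2}+MD^{-1/4}+M^{1/2}+M^{3/2}D^{-1/2}\\
&\ll D^{1/2}+M^{3/2}D^{-1/2}.
\end{aligned}
\end{equation}
In view of \eqref{pos}, this proves Lemma \ref{key} when $M\ge D^{2/3}/3$.

By \eqref{pos} and Lemma \ref{recip}(a), the right side of \eqref{first} also
bounds the sum of $|R_0(\ell)|$ over $M\le\ell\le2M$ with $(\ell,D)=1$. The same
sum is $\ll M$ by \eqref{rs}. Since $\min(M,D^{1/2})\le D^{1/4}M^{1/2}$, we get
\[\sum_{\ell\le M,\ (\ell,D)=1}|R_0(\ell)|\ll D^{1/4}M^{1/2}+M^{3/2}D^{-1/2}\]
for every $M$. For $|x_n|\le1$, the Hecke relations now give
\[\int\Big|\sum_{\substack{n\le N\\(n,D)=1}}x_n\lambda_f(n)\Big|^2\dd\mu_{0,0}
\ll N^\epsilon\sum_{d\le N}\sum_{\substack{\ell\le N^2/d^2\\(\ell,D)=1}}
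|R_0(\ell)|\ll N^\epsilon\big(D^{1/4}N+N^3D^{-1/2}\big).\]
We have $|\lambda_f(e)|=1$ for $e\mid D^\infty$, and
$\sum_{e\mid D^\infty}e^{-1/2}\ll D^\epsilon$. So a dyadic decomposition yields,
uniformly in real $v$,
\begin{equation}\label{short}
\int\Big|\sum_{n\le N}\frac{\lambda_f(n)}{n^{1/2-iv}}\Big|^2\dd\mu_{0,0}
\ll N^\epsilon\big(D^{1/4}+N^2D^{-1/2}\big).
\end{equation}

\subsection{The dual sum}
Now let $M<D^{2/3}/3$. Every $\ell$ with $V(\ell/M)\ne0$ is less than $D$. So
Lemma \ref{recip}(a) and \eqref{pos} apply to all such $\ell$, and we may drop the
condition $(\ell,D)=1$.

In the Mellin integral for $\sum_\ell\overline{\lambda_f(\ell)}V(\ell/M)$ we move
the contour far to the left and apply the functional equation. The terms with
$n>N:=D^{1+3\epsilon}/M$ are negligible. For the remaining terms we move the
contour back to $\Re s=1/2$. This crosses no poles, and on that line the ratio of
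gamma factors has modulus one. Apart from the polar term and a negligible error,
we obtain
\[\sum_\ell\overline{\lambda_f(\ell)}V\Big(\frac\ell M\Big)\ll M^{1/2}
\int_{\mathbb R}\Big|\sum_{n\le N}\frac{\lambda_f(n)}{n^{1/2-iv}}\Big|
\frac{\mathrm dv}{1+v^2}.\]
We integrate against $\mu_{0,2it}$ and use \eqref{cs}, \eqref{short} and
Lemma \ref{recip}(a). After multiplying by $M^{1/2}$, we find
\[\sum_{M\le\ell\le2M}P_t(\ell)\ll D^{3/4}+MD^{1/8}+M^{3/2}D^{-1/4}
+M^2D^{-1/2}.\]
The two middle terms are bounded by weighted geometric means of the outer ones.
This proves Lemma \ref{key}.

\section{Amplification}
We return to general $r$, and may assume that $q$ is large. We fix a small
$\delta_1>0$ and put $Z=H^{24}q^{\delta_1}$. In this section $\epsilon$ is small
in terms of $\delta_1$.

\subsection{Choice of the amplifier}
Let $U\ge2$ and $1/(2U)\le x\le1/2$. Then
\begin{equation}\label{cos}
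\#\{U\le n<2U:|\cos(t\log n)|<x\}\ll xU\log U .
\end{equation}
Indeed, the set is empty unless $|t|\gg1/\log U$, and $\cos(t\log y)$ has $O(1)$
zeros with $y\asymp U$. Let $\mathcal B$ be the set of primes with
$|\cos(t\log p)|<1/p$. By \eqref{cos} it has $O(\log U)$ elements in $[U,2U)$. So
we can fix a prime $p_0\notin\mathcal B$ with $p_0\nmid q$ and
$17\le p_0\ll\log^2q$.

Let $\mathcal S_0$ be the set of squarefree $n\le X$ whose prime factors satisfy
$\chi(p)=1$, $p\nmid qp_0$ and $p\notin\mathcal B$. Let
$\mathcal S=\{n\in\mathcal S_0:G(n)\ge1/Z\}$. This set is closed under taking
divisors. For $U$ a power of two, we call $[U,2U)$ \emph{rich} if it contains at
least $U/Z$ elements of $\mathcal S$. Let $\mathcal N$ be the set of
$n\in\mathcal S$ with $n\ge X/Z$, all of whose divisors lie in rich intervals.

\begin{lemma}\label{amp}
We have $\sum_{n\in\mathcal N}|\lambda_{f_0}(n)|\gg XH^{-3}q^{-\epsilon}$.
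\end{lemma}
\begin{proof}
Let $\Sigma$ be the corresponding sum over $\mathcal S_0$. Every $n\le X$ with
$(1*\chi)(n)\ne0$ is a product of coprime integers $a$ and $b\in\mathcal S_0$,
where each prime $p\,\|\,a$ divides $qp_0$ or lies in $\mathcal B$. The sum of
$a^{-2/3}$ over such $a$ is $\ll q^\epsilon$. Therefore
\begin{equation}\label{holder}
X/H\ll q^\epsilon\sum_a\min(X/a,\Sigma)\ll q^\epsilon X^{2/3}\Sigma^{1/3},
\end{equation}
and so $\Sigma\gg XH^{-3}q^{-\epsilon}$.

By \eqref{cos} we have
$\sum_{p\le X,\,p\notin\mathcal B}G(p)^{-1/2}/p\ll\log^2X$. H\"older's inequality
then gives $\sum_{p\le X,\,p\notin\mathcal B}G(p)^{-1/8}/p=o(\log X)$. Hence
$\sum_{n\in\mathcal S_0}G(n)^{-1/8}\ll X^{1+\epsilon}$, and
$|\mathcal S_0\setminus\mathcal S|\ll X^{1+\epsilon}Z^{-1/8}$. Each interval that
is not rich contains a divisor of at most $X/Z$ elements of $\mathcal S$. So
$|\mathcal S\setminus\mathcal N|\ll XZ^{-1}\log X$. Both sets contribute
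$o(\Sigma)$.
\end{proof}

\subsection{The amplified moment}
For $n\in\mathcal N$ the eigenvalues $\lambda_f(n)$ are real. Put
$x_n=\operatorname{sgn}\lambda_{f_0}(n)$ and
\[\mathcal M=\int\Big(\sum_{n\in\mathcal N}x_n\lambda_f(n)\Big)^2
\mathcal T\big(\overline{\lambda_f(p_0)}\big)^2\dd\mu_{it,it}(f).\]
The polynomial $\mathcal T$ has real coefficients. If $\chi(p_0)=1$, then
$\lambda_f(p_0)$ is real. If $\chi(p_0)=-1$, then $\lambda_f(p_0)$ is imaginary
and $\mathcal T$ is even. In both cases the integrand is non-negative. The roots
of $\mathcal T$ have modulus greater than $3$, so
$|\mathcal T(\overline{\lambda_{f_0}(p_0)})|\ge1$. Keeping only $f_0$, and using
Lemmas \ref{fside} and \ref{amp}, we get
\begin{equation}\label{lower}
\mathcal M\gg q^{-1}Z^{-1}X^2\,|L(\hf+it,f_0)L(\hf-it,f_0)|^2 .
\end{equation}

\begin{lemma}\label{upper}
We have $\mathcal M\ll q^\epsilon Z^{11}\big(X+r^\theta q^{-1/2}X^3\big)$.
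\end{lemma}
\begin{proof}
We omit factors $q^\epsilon$. For $(\ell,q)=1$ put
\[\mathcal Q(\ell)=\sum_{\substack{\ell_0\mid\ell\\
\ell/\ell_0\text{ admissible}}}\int
\big(\Lambda(\hf,g)^2+|\Lambda(\hf+2it,g)|^2\big)\dd m(g).\]
At $\alpha_1=\alpha_2=it$, Lemmas \ref{gside} and \ref{local} give
$P(\ell)\ll r^{\theta-1/2}\mathcal Q(\ell)$. We open the square and apply
Lemma \ref{recip}(b) with $\ell=n_1n_2/d^2$. The error terms sum to $O(X)$, and
$(n_1n_2)^{1/2}\ge X/Z$. Thus
\begin{equation}\label{open}
\mathcal M\ll X+r^{\theta-1/2}\frac ZX\sum_{j\le8}\sum_{n_1,n_2\in\mathcal N}
\ \sum_{d\mid(n_1,n_2)}d\,\mathcal Q\Big(\frac{p_0^jn_1n_2}{d^2}\Big).
\end{equation}
Each $d$ lies in a rich interval $[U,2U)$. Fix $j$ and $U$. The corresponding
part of the sum is $\ll U^2\sum_\ell\mathcal Q(p_0^j\ell)$, where $\ell$ runs
over the integers up to $X^2/U^2$ that are products of two elements of
$\mathcal S$.

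Let $d_1,d_2\in\mathcal S\cap[U,2U)$. Multiplication by $d_1d_2$ preserves
admissibility, and $G(p_0^j\ell d_1d_2)\ge p_0^{-1}Z^{-4}$. So \eqref{pos} and
the lower bound in Lemma \ref{local} give
\[\mathcal Q(p_0^j\ell)\ll Z^8(P_0+P_t)(p_0^j\ell d_1d_2).\]
We average this over the pairs $(d_1,d_2)$, of which there are at least
$U^2/Z^2$. Each integer occurs $O(q^\epsilon)$ times as $\ell d_1d_2$, and
$\ell d_1d_2\le4X^2$. Since $X^4\ge D^{5/4}$, Lemma \ref{key} gives
\[U^2\sum_\ell\mathcal Q(p_0^j\ell)\ll Z^{10}\big(D^{3/4}+X^4D^{-1/2}\big)
\ll Z^{10}X^4D^{-1/2}.\]
Inserting this into \eqref{open} proves the lemma.
\end{proof}

\section{Conclusion}
We combine \eqref{lower} with Lemma \ref{upper}, and recall that
$X=D^{5/16}r^{3/16}$. This gives
\begin{align*}
|L(\hf+it,f_0)L(\hf-it,f_0)|^2
&\ll q^\epsilon Z^{12}\big(qX^{-1}+r^\theta q^{1/2}X\big)\\
&=q^\epsilon Z^{12}\big(D^{11/16}r^{13/16}+D^{13/16}r^{11/16+\theta}\big).
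\end{align*}
Since $\theta\le1/8$, the right side is $\ll H^{288}q^{13/16+13\delta_1}$. As
$\delta_1$ is arbitrary, Theorem \ref{main} follows. Theorem \ref{mixed} follows
from Lemma \ref{key} with $t=0$, on keeping only the cusp forms with
$\ell_0=\ell$ and $|t_g|\le T$ in \eqref{pos}.

We turn to Corollary \ref{ring}. If $\psi^2=1$, then $L(s,\psi)$ is a product of
two Dirichlet $L$-functions, and the Burgess bound suffices. Otherwise
$L(s,\psi)=L(s,f_0)$ for a theta series $f_0$ to which Theorem \ref{main}
applies, with $\chi$ the character of the quadratic field. Its coefficients are
real, so $|L(\hf-it,f_0)|=|L(\hf+it,f_0)|$. It remains to show that we may take
$H\ll q^\epsilon$.

For (i) we use an argument of Vinogradov and Linnik \cite{VL}. The modulus $D$ is
squarefree apart from a factor dividing $8$. So by \cite{Bu} there is $c>0$ such
that $\sum_{n\le x}\chi(n)\ll x^{1-c}$ for $x\ge D^{3/10}$. We apply the
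hyperbola method, splitting the variable that carries $\chi$ at
$X^{24/25}\ge D^{3/10}$. With Siegel's theorem this gives, for some $c'>0$,
\[\sum_{n\le X}(1*\chi)(n)=XL(1,\chi)+O(X^{1-c'})\gg X^{1-\epsilon}.\]
Now repeat \eqref{holder} with $1$ in place of $|\lambda_{f_0}(n)|$. It shows
that $\gg X^{1-\epsilon}$ squarefree $n\le X$ are composed of split primes not
dividing $q$. If $\psi$ has odd order $k$, then
$|\lambda_{f_0}(p)|\ge2\sin(\pi/2k)$ at each such prime. Hence
$|\lambda_{f_0}(n)|\gg_kn^{-\epsilon}$ for these $n$, and $H\ll_kq^\epsilon$.

For (ii), let $\rho$ be the Artin representation attached to $f_0$, and consider
$(1\oplus\chi)\otimes\rho\otimes\bar\rho$. This contains the trivial
representation. Its $L$-function is a quotient of products of $O(1)$ finite order
Hecke $L$-functions, each of bounded degree and of conductor $q^{O(1)}$. This is
clear for dihedral $\rho$. In the other cases it follows from Brauer induction in
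a group of order at most $120$. The zero-free half-plane and the explicit formula
then give
\[\sum_{p\le X}(1+\chi(p))|\lambda_{f_0}(p)|^2\log p\gg X,\]
so $H\ll\log q$. This proves Corollary \ref{ring}.

Finally, let $K$ be a cubic field. If $K$ is cyclic, then $\zeta_K/\zeta$ is a
product of two Dirichlet $L$-functions of conductor $d_K^{1/2}$, and the Burgess
bound gives the exponent $3/16$. Otherwise $\zeta_K(s)=\zeta(s)L(s,\psi)$, where
$\psi$ is a cubic ring class character of $\mathbb Q(\sqrt{d_K})$ and $q=|d_K|$.
Corollary \ref{ring}(i) with $k=3$ now gives Theorem \ref{cubic}.

\end{document}
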